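\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\calB{{\mathcal B}}
\def\calF{{\mathcal F}}
\def\calL{{\mathcal L}}
\def\calX{{\mathcal X}}
\def\calZ{{\mathcal Z}}
\def\dbN{{\mathbb N}}
\def\dbQ{{\mathbb Q}}
\def\dbR{{\mathbb R}}
\def\dbZ{{\mathbb Z}}
\def\eps{\varepsilon}
\def\le{\leqslant} \def\ge{\geqslant}
\def\d{{\,{\rm d}}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\card}{card}

\begin{document}
\title[The large sieve with power moduli]{The large sieve with power moduli and the spacing of fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When $k\ge 2$, we consider the large sieve inequality for sums of length $N$ in which the moduli are the powers $q^k$ with $q\le Q$. Using the recent joint radical inequality, we show that it holds with constant $O(Q^{k+1+\eps}+N)$, as conjectured by Zhao. The underlying spacing estimate also yields a Bombieri--Vinogradov theorem of level $1/2$ for moduli that are cubes, fourth powers or fifth powers, and it settles Lenstra's problem on divisors in residue classes.
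\end{abstract}
\maketitle

\section{Introduction}
The classical large sieve inequality is sharp because the Farey fractions are, in essence, as well separated as their number permits. No such separation is available when the denominators are restricted to be perfect powers. Given complex numbers $c_n$, put
\[
S(\alpha)=\sum_{n=1}^Nc_ne(n\alpha),
\]
and denote by $\Delta_k(Q,N)$ the least number for which one always has
\begin{equation}\label{1.1}
\sum_{q\le Q}\sum_{\substack{a=1\\ (a,q)=1}}^{q^k}|S(a/q^k)|^2\le \Delta_k(Q,N)\sum_{n=1}^N|c_n|^2.
\end{equation}
The number of fractions here has order $Q^{k+1}$. By taking $S$ to have a single term, and then by taking $c_n=1$ for all $n$, one sees that $\Delta_k(Q,N)\gg Q^{k+1}+N$. The classical inequality, applied either to all of the moduli at once or to each in turn, gives
\[
\Delta_k(Q,N)\ll \min\{ Q^{2k}+N,\, Q^{k+1}+QN\}.
\]
This leaves the range $Q^k<N<Q^{2k}$ undecided. In 2004, Zhao \cite{Zha2004} conjectured that the lower bound is essentially the truth, so that
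\begin{equation}\label{1.2}
\Delta_k(Q,N)\ll Q^\eps (Q^{k+1}+N).
\end{equation}
As far as we know, this has not previously been established for any $k\ge 2$. In this paper we obtain it for every $k$, with no loss in the term $N$.

\begin{theorem}\label{theorem1.1}
Suppose that $k\ge 2$ and $\eps>0$. Then for all $Q\ge 1$ and $N\in \dbN$, one has
\[
\Delta_k(Q,N)\ll Q^{k+1+\eps}+N.
\]
\end{theorem}

All of our conclusions depend on one deep result, which we quote without proof. This is the \emph{joint radical inequality} of OpenAI \cite{OAI2026b}, a special case of Vojta's conjecture \cite[Conjecture 2.3]{Voj1998}. It is very recent, its source being a Lean formalisation (see also the preprint \cite{OAI2026a}). We use only the version over $\dbQ$ recorded by Radomskii \cite[Proposition 1.1]{Rad2026}, and we state this in full as Lemma \ref{lemma3.1}. The other results that we use are classical.

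The only property of a $k$-th power relevant to our argument is that its radical is small. When $m,w\in \dbN$, write
\[
\rad_w(m)=\prod_{\substack{p\mid m\\ p\nmid w}}p\qquad \text{and}\qquad \rad(m)=\rad_1(m).
\]
Let $\calF_w(Y)$ be the set of rational numbers $a/m$, with $a\in \dbZ$, $m\in \dbN$ and $(a,m)=1$, for which
\[
m\rad_w(m)\le Y.
\]
Our central result asserts that these fractions do not cluster.

\begin{theorem}\label{theorem1.2}
Suppose that $\eps>0$, that $1\le Y\le X$, and that $w$ is a natural number with $w\le X$. Then any real interval of length $\delta$ contains
\[
O(1+\delta YX^\eps)
\]
elements of $\calF_w(Y)$. The implicit constant depends only on $\eps$.
\end{theorem}

Since $\calF_w(Y)$ contains all fractions with denominator at most $\sqrt{Y}$, the exponent of $Y$ is best possible. The corresponding large sieve inequality treats all powers simultaneously.

\begin{theorem}\label{theorem1.3}
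Suppose that $\eps>0$. Then for all $Y\ge 1$ and $N\in \dbN$, one has
\[
\sum_{m\rad(m)\le Y}\sum_{\substack{a=1\\ (a,m)=1}}^m|S(a/m)|^2\ll (Y^{1+\eps}+N)\sum_{n=1}^N|c_n|^2.
\]
\end{theorem}

We record three applications. In the first, $\psi(x;m,a)$ denotes the sum of the von Mangoldt function $\Lambda(n)$ over $n\le x$ with $n\equiv a\pmod m$.

\begin{corollary}\label{corollary1.4}
Suppose that $2\le k\le 5$, and that $A$ and $\eps$ are positive. Then whenever $x\ge 2$ and $1\le Q^k\le x^{1/2-\eps}$, one has
\[
\sum_{Q<q\le 2Q}\max_{(a,q)=1}\Bigl| \psi(x;q^k,a)-\frac{x}{\varphi(q^k)}\Bigr| \ll \frac{xQ^{1-k}}{(\log x)^A}.
\]
\end{corollary}

The parameter $w$ in Theorem \ref{theorem1.2} gives access to problems about divisors.

\begin{corollary}\label{corollary1.5}
For each $\alpha>0$ there is a number $c(\alpha)$ with the following property. Whenever $n,q\in \dbN$ satisfy $q\ge n^\alpha$, and $(a,q)=1$, at most $c(\alpha)$ positive divisors of $n$ are congruent to $a$ modulo $q$.
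\end{corollary}

Finally, we count $k$-free numbers in short arithmetic progressions.

\begin{corollary}\label{corollary1.6}
Suppose that $k\ge 2$, that $q,H\in \dbN$ and $(a,q)=1$, and that the integers $a+qt$ $(0\le t<H)$ lie in $[1,x]$. Then the number of $k$-free integers amongst them is
\[
H\prod_{p\nmid q}(1-p^{-k})+O(x^\eps H^{1/k}).
\]
In particular, the least positive squarefree number in any reduced residue class modulo $q$ is $O(q^{1+\eps})$.
\end{corollary}

Earlier work towards (\ref{1.2}) has been most successful for squares, where Baier and Zhao \cite{BZ2008} showed that
\[
\Delta_2(Q,N)\ll (QN)^\eps \bigl( Q^3+N+\min\{ NQ^{1/2},N^{1/2}Q^2\}\bigr) .
\]
At the critical point $N=Q^3$, this misses (\ref{1.2}) by a factor $Q^{1/2}$. Larger values of $k$ have been treated by Weyl differencing and Fourier analysis \cite{BZ2005, Zha2004}, by means of Vinogradov's mean value theorem \cite{Hal2012, Mun2021}, and through additive energies \cite{BMS2022}. Each of these approaches loses a positive power of $Q$ at $N=Q^{k+1}$. In the other direction, Baier, Lynch and Zhao \cite{BLZ2019} proved that the factor $Q^\eps$ cannot be deleted from (\ref{1.2}) when $k=2$. We refer to Baier, Corrigan, Lynch and Zhao \cite{BCLZ2026} for recent work on square moduli and on general polynomial moduli.

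The case $k=2$ of Corollary \ref{corollary1.4} is a theorem of Baker \cite{Bak2017}, following work of Baier and Zhao \cite{BZ2006}. For higher powers, Baker \cite{Bak2012} obtained the exponent $9/20$ in place of $1/2$. Corollary \ref{corollary1.5} was proved for $\alpha>1/4$ by Lenstra \cite{Len1984}, who left open the question of smaller $\alpha$; see \cite{CHN2008} for a constructive treatment in the same range. For squarefree numbers up to $x$ in a reduced class modulo $q$, Hooley \cite{Hoo1975} gave the error term $O((x/q)^{1/2}+q^{1/2+\eps})$. The least such number was shown to be $O(q^{13/9+\eps})$ by Heath-Brown \cite{HB1982}, and $O(q^{36/25+\eps})$ for squarefree $q$ by Nunes \cite{Nun2017}. Granville \cite{Gra1998} deduced from the $abc$ conjecture that gaps between squarefree numbers are $O(x^\eps)$. The point of Corollary \ref{corollary1.6} is the strength and uniformity of its error term.

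Our proof of Theorem \ref{theorem1.2} attaches a three-term relation to each fraction in a short interval, and then examines $r$ of these relations together. The primes common to all of them are paid for only once, and for large $r$ their cost is negligible. This way of extracting a uniform bound from the joint radical inequality is taken from Radomskii \cite{Rad2026}, who used it to bound the number of divisors in short intervals and of lattice points on short arcs. In his problems the objects counted are tied to one integer from the outset. Our fractions need have no primes in common, and their numerators are arbitrary. We supply the common primes by measuring every fraction against a single auxiliary rational number. The numerator then cancels from the estimate, and the quantity left over is exactly $m\rad_w(m)$. The resulting argument is short.

We construct the three-term relations in \S2, and in \S3 we combine them to prove Theorems \ref{theorem1.1}, \ref{theorem1.2} and \ref{theorem1.3}. Corollary \ref{corollary1.4} is established in \S4. In \S5 we derive the two remaining corollaries, give a refinement for fractions not in lowest terms, and mention some problems left open.

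Implicit constants in the symbols $\ll$ and $O$ may depend on $\eps$, $k$, $A$ and $\alpha$, unless we indicate otherwise, and $\eps$ is an arbitrary positive number. The letter $p$ is reserved for primes. We write $e(z)=e^{2\pi iz}$, and $\|\theta\|$ for the distance from $\theta$ to the nearest integer. The $l$-fold divisor function is $\tau_l$, and $\tau=\tau_2$.

\section{Three-term relations}
Throughout this section we suppose that $0<\eps\le 1$, and that $X$, $Y$ and $w$ satisfy the hypotheses of Theorem \ref{theorem1.2}. Put $M=\lceil YX^\eps\rceil$, so that
\begin{equation}\label{2.1}
YX^\eps \le M\le 2YX^\eps\le 2X^2.
\end{equation}
We dissect the real line into the intervals
\[
I_b=\Bigl( \frac{b}{M},\frac{b+1}{M}\Bigr] \quad (b\in \dbZ).
\]
Our aim is to show that each of these contains $O(1)$ elements of $\calF_w(Y)$. As the latter set is invariant under integral translations, we may confine attention to a fixed integer $b$ with $M\le b<2M$. Thus $I_b\subseteq (1,2]$. We put $W=wbM$, and note from (\ref{2.1}) that
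\begin{equation}\label{2.2}
W\le 8X^5.
\end{equation}

We compare each fraction with the left endpoint of $I_b$ by introducing the set
\[
\calZ=\{ M\xi/b:\xi\in \calF_w(Y)\cap I_b\}.
\]
This is a set of rational numbers exceeding $1$, in bijective correspondence with $\calF_w(Y)\cap I_b$. An element $u/v$ of $\calZ$ gives rise to the relation $v+(u-v)=u$. We show that, once the primes dividing $W$ are set aside, the radical of this relation is smaller than its largest term.

\begin{lemma}\label{lemma2.1}
Suppose that $u/v\in \calZ$, where $u$ and $v$ are coprime natural numbers. Then $v<u\le 4X^3$, and
\[
\rad_W\bigl( uv(u-v)\bigr) \le uX^{-\eps}.
\]
\end{lemma}

\begin{proof}
Let $\xi=a/m$ be the corresponding element of $\calF_w(Y)\cap I_b$, written in lowest terms. Then
\[
\frac{u}{v}=\frac{aM}{bm}>1,
\]
whence $u\mid aM$ and $v\mid bm$. Since $m<a\le 2m\le 2X$, the first assertion follows from (\ref{2.1}). The same divisibility relations show that a prime which divides $uv$, but not $W$, must divide $am$. Consequently
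\begin{equation}\label{2.3}
\rad_W(uv)\le a\rad_w(m).
\end{equation}
On the other hand, since $0<\xi-b/M\le 1/M$, one has
\begin{equation}\label{2.4}
\frac{u-v}{u}=\frac{\xi-b/M}{\xi}\le \frac{m}{aM}.
\end{equation}
On multiplying (\ref{2.3}) and (\ref{2.4}), we obtain
\[
\rad_W\bigl( uv(u-v)\bigr) \le (u-v)\rad_W(uv)\le \frac{um\rad_w(m)}{M}\le \frac{uY}{M},
\]
and the second assertion also follows from (\ref{2.1}).
\end{proof}

A single such relation does not conflict with the $abc$ inequality, because the saving $X^\eps$ is much smaller than $W$. What matters is that $W$ is the same for every element of $\calZ$.

\section{Exploiting common prime factors}
We now state the joint radical inequality \cite{OAI2026b}, in the form given in \cite[Proposition 1.1]{Rad2026}. Its case $r=1$ is the $abc$ inequality.

\begin{lemma}\label{lemma3.1}
Let $r\in \dbN$, and let $\eta$ be a rational number with $0<\eta<1$. Then there exist a non-zero polynomial $P\in \dbQ[t_1,\ldots ,t_r]$ and a positive number $C_0$, depending only on $r$ and $\eta$, with the following property. Suppose that $u_j$ and $v_j$ are coprime natural numbers with $u_j>v_j$ $(1\le j\le r)$, and that
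\[
P(u_1/v_1,\ldots ,u_r/v_r)\ne 0.
\]
Then
\[
(1-\eta)\sum_{j=1}^r\log u_j\le \log \rad \Bigl( \prod_{j=1}^ru_jv_j(u_j-v_j)\Bigr) +C_0.
\]
\end{lemma}

\begin{proof}[The proof of Theorem \ref{theorem1.2}]
There is no loss in supposing that $\eps\le 1$, and we retain the notation of \S2. Fix a natural number $r\ge 14/\eps$ and a rational number $\eta$ with $0<\eta\le \eps/8$. Let $P$ and $C_0$ be as in Lemma \ref{lemma3.1}, and put $X_0=\max\{8,e^{C_0}\}$. All of these depend on $\eps$ alone.

Suppose first that $X>X_0$. We claim that $P$ vanishes at every point of $\calZ^r$. Otherwise, there are elements $u_j/v_j$ $(1\le j\le r)$ of $\calZ$, written in lowest terms, to which Lemma \ref{lemma3.1} applies. By Lemma \ref{lemma2.1}, one has
\[
\rad \Bigl( \prod_{j=1}^ru_jv_j(u_j-v_j)\Bigr) \le W\prod_{j=1}^r\rad_W\bigl( u_jv_j(u_j-v_j)\bigr) \le WX^{-r\eps}\prod_{j=1}^ru_j.
\]
We therefore deduce that
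\[
r\eps \log X\le \eta \sum_{j=1}^r\log u_j+\log W+C_0.
\]
Since $X>8$, it follows from Lemma \ref{lemma2.1} and (\ref{2.2}) that $u_j\le X^4$ and $W\le X^6$. Hence
\[
(r\eps-4r\eta-6)\log X\le C_0.
\]
The coefficient of $\log X$ is at least $\tfrac{1}{2}r\eps-6\ge 1$. This contradicts the hypothesis $X>X_0$, and so our claim is established.

A non-zero polynomial cannot vanish on the whole of $\calZ^r$ when $\card(\calZ)$ exceeds its degree, as one verifies by induction on the number of variables. Thus $\card(\calZ)\le \deg P$ when $X>X_0$. When $X\le X_0$, meanwhile, the interval $(1,2]$ contains at most $X_0^2$ fractions with denominator at most $Y$. In both cases, therefore, we have
\[
\card \bigl( \calF_w(Y)\cap I_b\bigr) \le \max\{ \deg P,X_0^2\}.
\]
By periodicity, this bound holds for every $b\in \dbZ$. An interval of length $\delta$ meets at most $\delta M+2$ of the intervals $I_b$, and so the theorem follows from (\ref{2.1}).
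\end{proof}

The passage from spacing to the large sieve is by the method of Gallagher \cite{Gal1967}.

\begin{proof}[The proof of Theorems \ref{theorem1.3} and \ref{theorem1.1}]
Let $J(\xi)$ be the interval of length $1/N$ centred at $\xi$. For any continuously differentiable function $G$, one has
\[
|G(\xi)|\le N\int_{J(\xi)}|G(\beta)|\d\beta +\frac{1}{2}\int_{J(\xi)}|G'(\beta)|\d\beta .
\]
We take $G=S^2$, and sum over $\xi\in \calF_1(Y)\cap (0,1]$. By Theorem \ref{theorem1.2} with $w=1$ and $X=Y$, the intervals $J(\xi)$ cover each point of $\dbR/\dbZ$ at most $O(1+Y^{1+\eps}/N)$ times. Thus
\[
\sum_{\xi\in \calF_1(Y)\cap (0,1]}|S(\xi)|^2\ll \Bigl( 1+\frac{Y^{1+\eps}}{N}\Bigr) \int_0^1\bigl( N|S(\beta)|^2+|S(\beta)S'(\beta)|\bigr) \d\beta .
\]
By Schwarz's inequality and Parseval's identity, the integral is at most $(1+2\pi)N\sum|c_n|^2$. This proves Theorem \ref{theorem1.3}.

When $m=q^k$ and $q\le Q$, one has $m\rad(m)\le Q^{k+1}$. Theorem \ref{theorem1.1} therefore follows on taking $Y=Q^{k+1}$ and replacing $\eps$ by $\eps/(k+1)$.
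\end{proof}

\section{Primes in progressions to power moduli}
Our goal in this section is Corollary \ref{corollary1.4}. With Theorem \ref{theorem1.3} available, we can follow a familiar route by way of Heath-Brown's identity and the fourth moment of $L$-functions.

Let $\rho(f)$ denote the least natural number whose $k$-th power is divisible by $f$. Then $f\mid q^k$ if and only if $\rho(f)\mid q$, and moreover
\begin{equation}\label{4.1}
f\le \rho(f)^k\quad \text{and}\quad f\rad(f)\le \rho(f)^{k+1}.
\end{equation}
When $R\ge 2$, let $\calX(R)$ be the set of primitive Dirichlet characters whose conductor $f$ satisfies $1<\rho(f)\le R$. We fix $\eps$ as in the statement of the corollary, and put
\[
F=R^{k+1+\eps/5}.
\]

\begin{lemma}\label{lemma4.1}
For $R\ge 2$, $N\ge 1$ and $t\in \dbR$, one has
\begin{equation}\label{4.2}
\sum_{\chi\in \calX(R)}\Bigl| \sum_{n\le N}c_n\chi(n)\Bigr|^2\ll (F+N)\sum_{n\le N}|c_n|^2
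\end{equation}
and
\begin{equation}\label{4.3}
\sum_{\chi\in \calX(R)}|L(\tfrac{1}{2}+it,\chi)|^4\ll F(\log 2R)^8(1+|t|)^{4k+4}.
\end{equation}
\end{lemma}

\begin{proof}
The usual argument with Gauss sums bounds the contribution of the primitive characters modulo $f$ to (\ref{4.2}) by the sum of $|S(a/f)|^2$ over the reduced residues $a$ modulo $f$. Thus (\ref{4.2}) follows from (\ref{4.1}) and Theorem \ref{theorem1.3}. The case $N=1$ shows that $\card(\calX(R))\ll F$.

Now let $\chi\in \calX(R)$ have conductor $f$, and write $s=\tfrac{1}{2}+it$. Put $\gamma(s)=\pi^{-s/2}\Gamma((s+\kappa)/2)$, where $\kappa$ is $0$ or $1$ according as $\chi$ is even or odd. The approximate functional equation \cite[Theorem 5.3]{IK2004} gives
\[
|L(s,\chi)|\le 2\Bigl| \sum_{n=1}^\infty \frac{\chi(n)}{n^s}\cdot \frac{1}{2\pi i}\int_{(\sigma)}\Bigl( \frac{\sqrt{f}}{n}\Bigr)^ze^{z^2}\frac{\gamma(s+z)}{\gamma(s)}\frac{{\rm d}z}{z}\Bigr| ,
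\]
in which each integral is independent of the choice of $\sigma>0$. When $z=\sigma+iy$ and $0<\sigma\le k+1$, Stirling's formula shows that
\[
e^{z^2}\gamma(s+z)/\gamma(s)\ll (1+|t|)^{k+1}e^{-|y|}.
\]
Put $K=R^{(k+1)/2}$. For the terms with $n>K$ we take $\sigma=k+1$. Since $f^{(k+1)/2}\le K^k$, these contribute $O((1+|t|)^{k+1})$. For the remaining terms we take $\sigma=1/\log 2R$, so that $f^{\sigma/2}\ll 1$. With this value of $\sigma$, we find that
\[
\frac{|L(s,\chi)|}{(1+|t|)^{k+1}}\ll 1+(\log 2R)\int_\dbR \Bigl| \sum_{n\le K}\frac{\chi(n)}{n^{s+\sigma+iy}}\Bigr| e^{-|y|}\d y.
\]
The square of the sum in the integrand has length $K^2\le F$. Apart from the factor $\chi(n)$, its coefficients are independent of $\chi$, and they are bounded by $\tau(n)n^{-1/2}$. Hence (\ref{4.3}) follows from H\"older's inequality and (\ref{4.2}).
\end{proof}

We may suppose that $x$ is large. Write $\calL=\log x$ and $\lambda=\calL^{-A-2}$. Fix a smooth function $\Phi$ with values in $[0,1]$, supported on $[\lambda,1]$, equal to $1$ on $[2\lambda,1-\lambda]$, and satisfying $\Phi^{(l)}\ll_l\lambda^{-l}$ for all $l$. Integration by parts shows that its Mellin transform obeys the bounds
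\begin{equation}\label{4.4}
\widetilde\Phi(\tfrac{1}{2}+it)\ll_l\lambda^{-l}(1+|t|)^{-l}\quad (l\in \dbN).
\end{equation}
We put
\[
\Psi(\chi)=\sum_{n=1}^\infty \Lambda(n)\chi(n)\Phi(n/x)\quad \text{and}\quad T(R)=\sum_{\chi\in \calX(R)}|\Psi(\chi)|.
\]

\begin{lemma}\label{lemma4.2}
There is a positive number $B=B(A,k)$ such that, for $2\le R\le x$, one has
\[
T(R)\ll \calL^B\bigl( x^{1/2}F+x^{4/5}F^{1/2}+x\bigr) .
\]
\end{lemma}

\begin{proof}
For $n\le x$, Heath-Brown's identity \cite[Proposition 13.3]{IK2004} asserts that
\[
\Lambda(n)=\sum_{j=1}^5(-1)^{j-1}\binom{5}{j}\sum_{\substack{m_1\cdots m_jn_1\cdots n_j=n\\ m_1,\ldots ,m_j\le x^{1/5}}}\mu(m_1)\cdots \mu(m_j)\log n_1.
\]
Let $V$ be a fixed smooth function, supported on $[\tfrac{1}{2},2]$, such that the sum of $V(n/N)$ over $N\in \{1,2,4,\ldots \}$ is $1$ for every $n\in \dbN$. We insert this partition of unity for each of the $2j$ variables, and refer to the parameter $N$ attached to a variable as its size. Only those terms in which the product of the sizes is at most $2^{10}x$ contribute to $\Psi(\chi)$. By Mellin inversion, therefore, $\Psi(\chi)$ is a linear combination with bounded coefficients of $O(\calL^{10})$ integrals
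\begin{equation}\label{4.5}
\int_\dbR \widetilde\Phi(\tfrac{1}{2}+it)x^{1/2+it}D(t,\chi)\d t,
\end{equation}
where $D(t,\chi)$ is a product of $2j$ Dirichlet polynomials, one for each variable. The factors arising from the variables $m_i$ have size at most $2x^{1/5}$.

We require two mean value estimates. First, consider any subproduct $D_0$ of $D$, and let $Z$ be the product of the sizes of its factors. Its coefficients are supported on $n\le 2^{10}Z$, and are $O(\calL\tau_{10}(n)n^{-1/2})$. Thus (\ref{4.2}) yields
\begin{equation}\label{4.6}
\sum_{\chi\in \calX(R)}|D_0(t,\chi)|^2\ll \calL^{102}(F+Z).
\end{equation}
Secondly, a factor of size $N$ arising from a variable $n_i$ has the shape
\[
E(t,\chi)=\sum_{n=1}^\infty \frac{\chi(n)U(n/N)}{n^{1/2+it}},
\]
where $U(y)$ is either $V(y)$ or $V(y)\log (Ny)$. Since $L(s,\chi)$ is entire, Mellin inversion gives
\[
E(t,\chi)=\frac{1}{2\pi}\int_\dbR \widetilde U(iy)N^{iy}L(\tfrac{1}{2}+i(t+y),\chi)\d y.
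\]
Here $\widetilde U(iy)\ll_l\calL(1+|y|)^{-l}$ for every $l$, and so it follows from (\ref{4.3}) and H\"older's inequality that
\begin{equation}\label{4.7}
\sum_{\chi\in \calX(R)}|E(t,\chi)|^4\ll \calL^{12}F(1+|t|)^{4k+4}.
\end{equation}
When $j=1$, we adjoin a second factor $E=1$ of size $1$, for which (\ref{4.7}) also holds.

Let $N\ge N'$ be the two largest sizes amongst the factors of type $E$. If $NN'\ge x^{2/5}$, then the product of the remaining sizes is $O(x^{3/5})$. We apply H\"older's inequality, using (\ref{4.7}) for these two factors and (\ref{4.6}) for the product of the others.

If instead $NN'<x^{2/5}$, then $N<x^{2/5}$, and every other factor has size at most $2x^{1/5}$. Starting from the factor of size $N$, we adjoin factors one at a time until the product of their sizes reaches $x^{2/5}$, or until none remain. This splits $D$ into two subproducts whose total sizes $Z_1$ and $Z_2$ satisfy $Z_1,Z_2\ll x^{3/5}$ and $Z_1Z_2\ll x$. We then apply Cauchy's inequality and (\ref{4.6}). In either case, we arrive at the bound
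\[
\sum_{\chi\in \calX(R)}|D(t,\chi)|\ll \calL^{102}(1+|t|)^{2k+2}\bigl( F+x^{3/10}F^{1/2}+x^{1/2}\bigr) .
\]
The lemma follows from (\ref{4.5}) and (\ref{4.4}), with $l=2k+4$.
\end{proof}

\begin{proof}[The proof of Corollary \ref{corollary1.4}]
Suppose that $Q<q\le 2Q$ and $(a,q)=1$. Inserting the weight $\Phi(n/x)$ alters $\psi(x;q^k,a)$ by $O(\lambda x\calL Q^{-k})$. We expand the weighted sum in characters modulo $q^k$, and replace each by the primitive character inducing it, at a total cost $O(\calL^2)$. By the prime number theorem, the trivial character contributes $(x+O(\lambda x))/\varphi(q^k)$. Since $\varphi(q^k)\gg Q^k/\calL$, we obtain
\[
\psi(x;q^k,a)-\frac{x}{\varphi(q^k)}\ll \calL Q^{-k}\Bigl( \lambda x+\sum_{\substack{f\mid q^k\\ f>1}}\ \sideset{}{^*}\sum_{\chi\bmod f}|\Psi(\chi)|\Bigr) ,
\]
where the asterisk restricts the sum to primitive characters. A given conductor $f$ occurs for at most $2Q/\rho(f)$ values of $q$. After a dyadic dissection of the range of $\rho(f)$, it therefore suffices to show that
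\begin{equation}\label{4.8}
R^{-1}T(R)\ll x\calL^{-A-2}\quad (2\le R\le 4Q).
\end{equation}

When $R\le \calL^{B+A+2}$, both the conductors and the number of characters are bounded by a power of $\calL$, and (\ref{4.8}) follows from the Siegel--Walfisz theorem by partial summation. For larger $R$ we use Lemma \ref{lemma4.2}. One has $R^k\ll x^{1/2-\eps}$, and the hypothesis $k\le 5$ ensures that $(k-1)/2\le 2k/5$. Hence
\begin{align*}
R^{-1}T(R)&\ll \calL^B\bigl( x^{1/2}R^{k+\eps/5}+x^{4/5}R^{2k/5+\eps/10}+xR^{-1}\bigr) \\
&\ll \calL^B\bigl( x^{1-3\eps/10}+xR^{-1}\bigr) .
\end{align*}
This confirms (\ref{4.8}), and completes the proof.
\end{proof}

\section{Corollaries and refinements}
The two remaining corollaries rest on the observation that the terms of an arithmetic progression are the denominators of fractions lying very close together.

\begin{lemma}\label{lemma5.1}
Let $X$, $Y$ and $w$ be as in Theorem \ref{theorem1.2}. Suppose that $q\in \dbN$, $(a,q)=1$ and $1\le N_1\le N_2$. Then the number of integers $m\in [N_1,N_2]$ with $m\equiv a\pmod q$ and $m\rad_w(m)\le Y$ is
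\[
\ll 1+\frac{YX^\eps}{q}\Bigl( \frac{1}{N_1}-\frac{1}{N_2}\Bigr) .
\]
\end{lemma}

\begin{proof}
Fix an integer $c$ with $ca\equiv -1\pmod q$. For each $m$ in question, the number $h=(1+cm)/q$ is an integer, and it is coprime to $m$ because $qh-cm=1$. Thus
\[
\frac{h}{m}=\frac{c}{q}+\frac{1}{qm}
\]
belongs to $\calF_w(Y)$. These fractions are distinct, and they lie in an interval of length $(N_1^{-1}-N_2^{-1})/q$. The conclusion now follows from Theorem \ref{theorem1.2}.
\end{proof}

\begin{proof}[The proof of Corollary \ref{corollary1.5}]
We may suppose that $\alpha\le 1$. The interval $[1,n]$ is covered by the intervals $[N_1,N_2]$ with
\[
N_1=n^{j\alpha/2}\quad \text{and}\quad N_2=n^{(j+1)\alpha/2}\quad (j\in \dbZ,\ 0\le j\le 2/\alpha).
\]
For each of these we apply Lemma \ref{lemma5.1} with $w=n$, $X=n^2$, $Y=N_2$ and $\eps=\alpha/4$. Every divisor $m$ of $n$ satisfies $\rad_n(m)=1$. The number of such divisors in $[N_1,N_2]$ that are congruent to $a$ modulo $q$ is therefore
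\[
\ll 1+\frac{N_2n^{\alpha/2}}{qN_1}=1+\frac{n^\alpha}{q}\le 2.
\]
Summing over $j$ completes the proof.
\end{proof}

\begin{proof}[The proof of Corollary \ref{corollary1.6}]
Put $D=H^{1/k}$, and detect $k$-free numbers $m$ by means of the sum $\sum_{d^k\mid m}\mu(d)$. The number of terms of the progression divisible by $d^k$ is $Hd^{-k}+O(1)$ when $(d,q)=1$, and otherwise it is $0$. Since $HD^{1-k}=D$, the integers $d\le D$ contribute
\[
H\prod_{p\nmid q}(1-p^{-k})+O(D).
\]

A term $m$ divisible by $d^k$ for some $d>D$ satisfies $\rad(m)\le mD^{1-k}$. Consider those terms of this type that lie in $[N,2N]$, where $1\le N\le x$. If there are any, let $N_1$ and $N_2$ be the least and the greatest, so that $N_1^{-1}-N_2^{-1}\le qHN^{-2}$. By Lemma \ref{lemma5.1} with $w=1$, $X=4x^2$ and $Y=4N^2D^{1-k}$, their number is
\[
\ll 1+x^{2\eps}HD^{1-k}\ll x^{2\eps}D.
\]
The integers $d>D$ contribute at most $\tau(m)\ll x^\eps$ for each such term, and there are $O(\log 2x)$ dyadic ranges. The asymptotic formula follows on adjusting $\eps$.

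For the final assertion, we may suppose that $\eps\le 1$ and $1\le a\le q$. Take $k=2$, $H=\lceil q^\eps\rceil$ and $x=qH\le q^2$, and apply the asymptotic formula with $\eps/8$ in place of $\eps$. The main term is at least $H/\zeta(2)$, and the error term is $O(H^{3/4})$. Thus the progression contains a squarefree number whenever $q$ is large in terms of $\eps$. For the finitely many remaining moduli, one takes $H$ to be a sufficiently large constant.
\end{proof}

The fractions in (\ref{1.1}) are in lowest terms. When this condition is dropped, one good approximation $a/q_0^k$ to a real number generates another for every multiple of $q_0$. Our next result shows that no larger excess can occur.

\begin{theorem}\label{theorem5.2}
Suppose that $k\ge 2$, $\theta\in \dbR$ and $\delta\ge 0$. Let $\calB$ be the set of natural numbers $q\le Q$ for which $\|\theta q^k\|\le \delta q^k$. If $\calB$ is non-empty, and $q_0$ is its least element, then
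\[
\lfloor Q/q_0\rfloor \le \card(\calB)\ll Q/q_0+\delta Q^{k+1+\eps}.
\]
\end{theorem}

\begin{proof}
An integer $q\le Q$ lies in $\calB$ precisely when $[\theta-\delta,\theta+\delta]$ contains a reduced fraction whose denominator $m$ satisfies $\rho(m)\mid q$. This gives the lower bound. It also shows that $\rho(m)\in \calB$ for every such $m$, whence $q_0\le \rho(m)\le Q$.

Let $R=2^jq_0\le Q$, with $j\ge 0$. By (\ref{4.1}) and Theorem \ref{theorem1.2}, the number of these fractions with $R\le \rho(m)<2R$ is $O(1+\delta R^{k+1+\eps})$. Each accounts for at most $Q/R$ elements of $\calB$. The upper bound follows on summing over $j$.
\end{proof}

We close with three problems. The first concerns the factor $Q^\eps$ in Theorem \ref{theorem1.1}. Some factor of this kind is needed when $k=2$, in view of \cite{BLZ2019}, and one would like to know its true size. Our constants depend on the quantities $\deg P$ and $C_0$ of Lemma \ref{lemma3.1}, for which we have no explicit bounds. For the same reason we give no explicit value for $c(\alpha)$ in Corollary \ref{corollary1.5}.

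Secondly, the restriction $k\le 5$ in Corollary \ref{corollary1.4} is not a defect of the large sieve. It comes from the term $x^{4/5}F^{1/2}$ in Lemma \ref{lemma4.2}, which reflects a product of five Dirichlet polynomials of length $x^{1/5}$. To reach the level $1/2$ for larger $k$ by this route, one would need a better treatment of such products.

Finally, the method says little about moduli that are sparse but have large radical. If $g\in \dbZ[t]$ has degree $k$ and $\nu$ distinct complex zeros, and is positive on $\dbN$, then $g(q)\rad(g(q))\ll_gq^{k+\nu}$. Theorem \ref{theorem1.3} consequently gives the large sieve constant $O_g(Q^{k+\nu+\eps}+N)$ for the moduli $g(q)$ with $q\le Q$. When $\nu=k$, this is no better than the classical bound.

\providecommand{\bysame}{\leavevmode\hbox to3em{\hrulefill}\thinspace}
\end{document}
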